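\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\omstar}{\Omega^*}
\newcommand{\omclose}{\overline{\Omega}}
\newcommand{\omstarclose}{\overline{\omstar}}
\newcommand{\ubar}{\bar{u}}
\newcommand{\chat}{\hat{c}}

\title{$SBV$ regularity of optimal transport maps on surfaces without the Ma--Trudinger--Wang condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that on every closed real analytic surface, and in the plane for every twisted, nondegenerate, real analytic cost, the optimal map between densities bounded away from zero and infinity is a special function of bounded variation. No curvature condition on the cost and no convexity of the domains is needed. For costs of class $C^s$ this fails, and we find the sharp substitute: the singular part of the derivative is carried by a set of dimension at most $1+\frac{1}{s-1}$.
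\end{abstract}

\section{Introduction}
This paper is about the regularity that an optimal transport map keeps when it is allowed to be discontinuous.

Let $f$ and $g$ be densities of equal mass on $\Omega$ and $\omstar$, and let $c$ be a cost function. The optimal map $T$ maximizes $\int_\Omega c(x,T(x))f(x)\,dx$ among the maps that send $f$ to $g$. It comes from a semiconvex potential $u$ through the relation $\nabla u(x)=\nabla_xc(x,T(x))$, and almost everywhere
\begin{equation*}
\det\left(\nabla^2u-\nabla_x^2c(x,T)\right)=\lvert\det\nabla^2_{x,y}c(x,T)\rvert\,\frac{f}{g\circ T}.
\end{equation*}

Suppose the cost satisfies the weak form (A3w) of the condition of Ma, Trudinger, and Wang \cite{MTW}, and the domains are suitably convex. For smooth densities, Trudinger and Wang \cite{TW} proved that $T$ is smooth, and Kitagawa \cite{K} obtained it as the limit of a parabolic flow. For densities that are only bounded above and below, $T$ is H\"older continuous \cite{FKM,GK} and lies in a Sobolev space. The Sobolev regularity was proved by De Philippis and Figalli, in \cite{DF1} for the quadratic cost (see also \cite{DFS,S}) and in \cite{DF2} under (A3w).

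By a theorem of Loeper \cite{L}, discontinuous optimal maps exist as soon as (A3w) fails, for instance on any surface that has a point of negative curvature. In this generality, De Philippis and Figalli \cite{DF4} showed that for continuous densities $T$ is regular outside a closed null set, and Chen and Figalli \cite{CF} proved Sobolev estimates there. The problem of finding the true size of the singularities was raised in \cite{DF3}. For the quadratic cost with a nonconvex target they are known to have codimension one, by the work of Figalli \cite{F} and of Chen, Li, Li, Liu, and Wu \cite{CLLLW}; see also \cite{MR}. For general costs we know of no result giving codimension one.

We answer the question, in two dimensions, for the singular part of the derivative. Semiconvexity makes $T$ a map of bounded variation, so
\begin{equation*}
DT=\nabla T\,dx+D^jT+D^cT.
\end{equation*}
The jump part $D^jT$ records tearing along rectifiable curves, and the Cantor part $D^cT$ contains every other singularity. We prove that $D^cT=0$ for real analytic costs, and on all closed real analytic surfaces, when the densities are merely bounded above and below. Thus the $W^{2,1}$ theorem holds without (A3w), except for the jumps that cannot be avoided. For $C^\infty$ costs a Cantor part can occur, but it is carried by a set of dimension one. We do not treat higher dimensions, and we do not estimate the closure of the set of discontinuities.

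Without (A3w) the sections of $u$ need not even be connected, so the method of \cite{DF1,DF2} is not available. As Ambrosio, De Philippis, and Kirchheim \cite{ADK} did for the quadratic cost, we work on the graph of $\partial u$, which is a Lipschitz surface (see \cite{AA}). A Cantor part gives a subset of this surface that has positive area and carries no mass. At a density point of this subset the tangent plane is totally null for the metric of Kim and McCann \cite{KM}. We show that the graph has contact of infinite order there with a product of two $c$-segments, and that the cost splits on this product to infinite order. An analytic cost then splits exactly, and in that case a doubling estimate forbids contact of infinite order.

The following table lists the main notation.

\medskip
\begin{tabular}{lll}
Notation & Meaning & Location\\
\hline
$\Gamma$, $\gamma$ & Contact set and optimal plan & Section~\ref{sec:prelim}\\
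$\pi$, $\pi^*$ & Projections to the source and target & Section~\ref{sec:prelim}\\
$w$ & $\nabla^2u-\nabla^2_xc(x,T)$ & \eqref{jacobian}\\
$G$, $\Psi$ & Graph of $\partial u$ and its parametrization & Section~\ref{sec:null}\\
$Z$, $Z'$ & Compact subsets of $\Gamma$ without mass & Section~\ref{sec:null}\\
$R$, $R_1$ & Nonlinear part of the normalized cost & \eqref{normalform}\\
$\Gamma_\tau$, $h(\tau)$ & Piece of $\Gamma$ of size $\tau$, and its height & Before \eqref{flat}
\end{tabular}

\section{Background on Optimal Transport}\label{sec:prelim}
We work in one of two settings.

\medskip
\noindent(E) $\Omega$ and $\omstar$ are bounded open subsets of $\R^2$, and $\partial\omstar$ is covered, up to an $\HH^1$-null set, by countably many $C^1$ arcs. (Every Lipschitz domain qualifies.) The cost satisfies
\begin{gather}
c\in C^s\text{ near }\omclose\times\omstarclose,\text{ for some }2<s\leq\infty,\tag{A0}\\
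y\mapsto\nabla_xc(x,y)\text{ and }x\mapsto\nabla_yc(x,y)\text{ are injective on }\omstarclose\text{ and }\omclose,\tag{A1}\\
\det\nabla^2_{x,y}c\neq0\text{ on }\omclose\times\omstarclose.\tag{A2}
\end{gather}
For finite $s$, $C^s$ means $C^{k,\alpha}$ with $s=k+\alpha$ and $0<\alpha\leq1$.

\medskip
\noindent(R) $\Omega=\omstar=M$ is a smooth, closed, connected Riemannian surface and $c=-d^2/2$. Here we put $s=\infty$, and identify vectors with covectors.

\medskip
In both settings $f$ and $g$ are measurable, have the same integral, and satisfy
\begin{equation}\label{densitybound}
0<\lambda\leq f,g\leq\Lambda<\infty
\end{equation}
on $\Omega$ and $\omstar$ respectively. The rest of this section is standard; see \cite[Chapters 5, 10, and 11]{V} and \cite{Mc}.

There are continuous Kantorovich potentials with
\begin{equation*}
u(x)=\max_{y\in\omstarclose}\,(c(x,y)-v(y)),\qquad v(y)=\max_{x\in\omclose}\,(c(x,y)-u(x)),
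\end{equation*}
and they are locally semiconvex in $\Omega$ and $\omstar$. We write $\partial u$, $\partial v$ for the ordinary subdifferentials. In setting (E), the map $(x,y)\mapsto(x,\nabla_xc(x,y))$ is a $C^1$ diffeomorphism near $\omclose\times\omstarclose$, and we write its inverse as $y=Y(x,p)$. In setting (R) we let $Y(x,p)=\exp_xp$. The \emph{contact set} is
\begin{align*}
\Gamma&=\{(x,\nabla_xc(x,y))\mid x\in\omclose,\ y\in\omstarclose,\ u(x)+v(y)=c(x,y)\}&&\text{in (E)},\\
\Gamma&=\{(x,p)\in T^*M\mid u(x)+v(\exp_xp)=-\lvert p\rvert^2/2\}&&\text{in (R)}.
\end{align*}
To a point $\zeta=(x,p)$ we attach $\pi(\zeta)=x$, $\pi^*(\zeta)=y=Y(x,p)$, and a covector $q$ at $y$. In (E) it is $\nabla_yc(x,y)$, and in (R) it is minus the velocity of $t\mapsto\exp_x(tp)$ at $t=1$.

The set $\Gamma$ is compact and projects onto $\omclose$ and $\omstarclose$. On $\Gamma$ we have $p\in\partial u(x)$ if $x\in\Omega$, and $q\in\partial v(y)$ if $y\in\omstar$. A point of $\Gamma$ is determined by $(y,q)$, and by compactness it depends continuously on this pair. Where $u$ is differentiable, $(x,\nabla u(x))$ is the only point of $\Gamma$ over $x$, and $T(x)=Y(x,\nabla u(x))$ is the optimal map. Let $\gamma$ be the image of $f\,dx$ under $x\mapsto(x,\nabla u(x))$. Since $u$ and $v$ are differentiable almost everywhere,
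\begin{equation}\label{marginals}
\gamma(A)=\int_{\pi(A)\cap\Omega}f=\int_{\pi^*(A)\cap\omstar}g\qquad\text{for Borel }A\subset\Gamma.
\end{equation}

\begin{defin}
A point $(x,p)\in\Gamma$ is conjugate if we are in setting (R) and the differential of $\exp_x$ at $p$ is singular.
\end{defin}

Near a nonconjugate point of $\Gamma$ over $\Omega$, we may use $(x,y)$ as coordinates in place of $(x,p)$. In setting (R) we then replace $c$ by the function $-\lvert p\rvert^2/2$ of $(x,y)$. This function is at most $-d^2/2$, has nondegenerate mixed Hessian, and is smooth, or analytic if the metric is. In both settings, $p=\nabla_xc$ and $q=\nabla_yc$, and for $(x,y),(x',y')\in\Gamma$ in such a neighborhood,
\begin{gather}
u(x)-u(x')\geq c(x,y')-c(x',y'),\label{support}\\
c(x,y)+c(x',y')-c(x,y')-c(x',y)\geq0.\label{monotone}
\end{gather}
For almost every $x$ with $(x,\nabla u(x))$ in this neighborhood, the pointwise derivatives given by Aleksandrov's theorem satisfy
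\begin{equation}\label{jacobian}
w:=\nabla^2u-\nabla^2_xc(x,T)=\nabla^2_{x,y}c(x,T)\,\nabla T\geq0,\qquad\det w\geq\frac1C.
\end{equation}
The last bound comes from the Jacobian equation and \eqref{densitybound}.

For $BV$ functions we follow \cite{AFP}, with $M$ embedded in a Euclidean space. A map is in $SBV$ if it is in $BV$ and its derivative has no Cantor part. We have $\nabla u\in BV_{loc}(\Omega)$. As $Y$ is Lipschitz, $T\in BV_{loc}(\Omega)$ too, and the singular part of $\lvert DT\rvert$ is at most a constant times that of $\lvert D^2u\rvert$. The set $\NN\subset\Omega$ where $u$ is not differentiable is countably $1$-rectifiable, and a Cantor part gives no mass to such a set \cite[Proposition 3.92]{AFP}.

\section{The Main Theorems}
\begin{thm}\label{thm:analytic}
Assume (E) with $c$ real analytic, or (R) with a real analytic metric, and let $f$ and $g$ satisfy \eqref{densitybound}. Then the singular part of $D^2u$ is concentrated on $\NN$. Hence $\nabla u$ and $T$ belong to $SBV_{loc}(\Omega)$.

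In particular, $T$ is of class $W^{1,1}_{loc}$ in every open set where it is continuous.
\end{thm}

\begin{thm}\label{thm:smooth}
Assume (E) or (R), and let $f$ and $g$ satisfy \eqref{densitybound}. Then the singular parts of $D^2u$ and $DT$ in $\Omega$ are concentrated on a set of Hausdorff dimension at most $1+\frac1{s-1}$. For smooth costs, and on every smooth closed surface, this dimension is at most one.
\end{thm}

In setting (E) neither statement can be improved, even for constant densities.

\begin{thm}\label{thm:sharp}
For each $2<s\leq\infty$ there are $c$, $\Omega$, and $\omstar$ as in (E) such that the optimal map for $f=g=1$ is a homeomorphism with $D^cT\neq0$, and $D^cT$ vanishes on every set of dimension less than $1+\frac1{s-1}$.
\end{thm}

\section{Reduction to Null Points}\label{sec:null}
Fix a small coordinate disc $B\Subset\Omega$. Take $\kappa$ so large that $\ubar=u+\kappa\lvert x\rvert^2/2$ satisfies $D^2\ubar\geq I$ near $\overline B$. Then $\ubar^*(z)=\max_{\overline B}(z\cdot x-\ubar(x))$ is $C^{1,1}$, and
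\begin{equation*}
\Psi(z)=(\nabla\ubar^*(z),\,z-\kappa\nabla\ubar^*(z))
\end{equation*}
is a bi-Lipschitz map from the open set $\{\nabla\ubar^*\in B\}$ onto
\begin{equation*}
G=\{(x,p)\mid x\in B,\ p\in\partial u(x)\}.
\end{equation*}
Density points and tangent planes on $G$ are understood through $\Psi$. In particular, $G$ has a tangent plane at $\Psi(z)$ if $\Psi$ is differentiable at $z$.

The trace of a symmetric $2\times2$ matrix $\geq I$ is at most twice its determinant. By mollification and the weak continuity of the Monge--Amp\`ere measure, $\Delta\ubar(A)\leq2\lvert\partial\ubar(A)\rvert$ for Borel $A\subset B$. Therefore
\begin{equation}\label{areacontrols}
\lvert D^2\ubar\rvert(A)\leq C\,\HH^2(G\cap\pi^{-1}(A)).
\end{equation}
The singular part of $D^2u$ on $B\setminus\NN$ is carried by countably many compact sets $K\subset B\setminus\NN$ of zero area. We fix one, and study the compact set
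\begin{equation*}
Z=G\cap\pi^{-1}(K)=\{(x,\nabla u(x))\mid x\in K\}\subset\Gamma.
\end{equation*}

\begin{defin}
A nonconjugate point $\zeta_0\in Z$, with coordinates $(x_0,y_0)$, is a null point if the following hold.
\begin{enumerate}
\item $G$ has a tangent plane at $\zeta_0$, which in the coordinates $(x,y)$ is spanned by vectors of the form $(e,0)$ and $(0,e^*)$.
\item $\zeta_0$ is a density point of $Z'$. Here $Z'=Z$ if $y_0\in\omstar$, and $Z'=Z\cap\{y\in\Sigma\}$ for some compact embedded $C^1$ arc $\Sigma$ if $y_0\in\partial\omstar$.
\end{enumerate}
\end{defin}

\begin{lemma}\label{lem:aenull}
$\HH^2$-almost every nonconjugate point of $Z$ is a null point.
\end{lemma}
\begin{proof}
The set $\pi(Z)$ has zero area. So does $\pi^*(Z)$, by \eqref{marginals} and $\lvert\partial\omstar\rvert=0$. By the area formula, at almost every point of $Z$ the differentials of $\pi$ and $\pi^*$ both have a kernel in the tangent plane. This is the first condition.

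Let $N_0$ be the $\HH^1$-null part of $\partial\omstar$ that is not covered by the arcs. The Lipschitz functions $y_i\circ\Psi$ take a null set of values on $\{y\in N_0\}$, so their differentials vanish almost everywhere on that set. Since $e^*\neq0$, the set $Z\cap\{y\in N_0\}$ is negligible. The second condition now follows from the Lebesgue density theorem.
\end{proof}

From here to the end of Section~\ref{sec:doubling} we fix a null point $\zeta_0$. Constants may depend on it.

We first pass to the usual $c$-exponential coordinates (cf.\ \cite{FKM}). Let $c_0=c$ if $s=\infty$. If $s=k+\alpha$, let $c_0$ be the Taylor polynomial of $c$ of degree $k$ at $(x_0,y_0)$. Take
\begin{equation*}
\nabla_yc_0(x,y_0)-\nabla_yc_0(x_0,y_0),\qquad
\left(\nabla^2_{x,y}c_0(x_0,y_0)\right)^{-1}\left(\nabla_xc_0(x_0,y)-\nabla_xc_0(x_0,y_0)\right)
\end{equation*}
as the new $x$ and $y$. Subtract $c_0(x,y_0)+c_0(x_0,y)-c_0(x_0,y_0)$ from $c$, and change $u$, $v$, $p$, $q$ accordingly, with $u(0)=v(0)=0$. The facts in Section~\ref{sec:prelim} remain true locally, with new constants. At $\zeta_0$ we now have $x=y=p=q=0$, and
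\begin{equation}\label{normalform}
c(x,y)=x\cdot y+R(x,y)+R_1(x,y).
\end{equation}
Here $R$ is smooth and vanishes, together with its gradient, on $\{x=0\}$ and on $\{y=0\}$. In particular $R$ vanishes to fourth order at the origin. If $s<\infty$ then $\lvert\nabla^iR_1\rvert\leq C\lvert(x,y)\rvert^{s-i}$ for $i\leq2$. If $s=\infty$ then $R_1=0$, and $R$ is analytic whenever $c$ is.

The set $Z'$ has points within $o(\tau)$ of $\tau(e,\pm e^*)$. Applying \eqref{monotone} to these points and the origin gives $e\cdot e^*=0$. After one rotation of both $x$ and $y$, the tangent plane is $\{x_2=y_1=0\}$.

Let $\Gamma[\tau_1,\tau_2]$ be the set of points of $\Gamma$, in a fixed small neighborhood of $\zeta_0$, with $\lvert x_1\rvert\leq\tau_1$ and $\lvert y_2\rvert\leq\tau_2$. Write
\begin{equation*}
\Gamma_\tau=\Gamma[\tau,\tau],\qquad h(\tau)=\sup_{\Gamma_\tau}\max(\lvert x_2\rvert,\lvert y_1\rvert).
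\end{equation*}
As $\tau\to0$,
\begin{gather}
0<h(\tau)=o(\tau),\label{flat}\\
\HH^2(\Gamma_\tau\setminus Z')=o(\tau^2),\label{density}\\
\left\lvert[-\tau,\tau]^2\setminus\{(x_1,y_2)\mid(x,y)\in Z'\cap\Gamma_\tau\}\right\rvert=o(\tau^2).\label{cover}
\end{gather}
Indeed, $u$ is differentiable at $0$, so $\pi(\Gamma_\tau)$ is a neighborhood of $0$ and $h(\tau)>0$. The rest of \eqref{flat}, and \eqref{density}, restate the definition of a null point. For \eqref{cover}, the map $(x_1,y_2)\circ\Psi$ is Lipschitz and has an invertible differential at $\Psi^{-1}(\zeta_0)$. By Brouwer's theorem, its image of the disc of radius $C\tau$ about that point contains $[-\tau,\tau]^2$. The part of this disc outside $\Psi^{-1}(Z')$ has an image of area $o(\tau^2)$.

The next lemma takes the place of the convexity of sections.

\begin{lemma}\label{lem:fill}
Let $\tau$ be small and $(x,y),(x',y')\in Z'\cap\Gamma_\tau$.
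\begin{enumerate}
\item If $x_1=x_1'$ and $x\neq x'$, the segment $[x,x']$ lies in $\Omega\cap\pi(\Gamma_{2\tau})$.
\item If $y_2=y_2'$ and $y\neq y'$, the segment $[y,y']$ lies in $\omstar\cap\pi^*(\Gamma_{2\tau})$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove the first statement without using that $u$ is differentiable at $0$, since $v$ may not be. By \eqref{support}, $u\leq C\tau^2$ on $\pi(\Gamma_\tau)$. By semiconvexity, any $\bar p\in\partial u(0)$ then satisfies $\bar p\cdot\tilde x\leq C\tau^2$ for $\tilde x\in\pi(\Gamma_\tau)$. By \eqref{flat} and \eqref{cover}, we may take $\tilde x=(\pm\tau,0)+o(\tau)$. Hence $\bar p_1=0$.

Let $x''\in[x,x']$ be an interior point of the segment, and let $(x'',p'')$ be any point of $\Gamma$ over it. By upper semicontinuity of $\partial u$, $p_1''\to0$ uniformly as $\tau\to0$. At the two ends of the segment, $\lvert p_2\rvert=\lvert c_{x_2}\rvert\leq\tau+o(\tau)$. The segment is vertical and has length $o(\tau)$, so semiconvexity gives $\lvert p_2''\rvert\leq\tau+o(\tau)$. Thus $(x'',p'')$ tends to $\zeta_0$, and has coordinates $(x'',y'')$. With $\rho=\max(\lvert x_1''\rvert,\lvert y_2''\rvert)$, \eqref{normalform} and \eqref{flat} give $\lvert y_2''\rvert\leq\lvert p_2''\rvert+o(\rho)$. Hence $\rho\leq2\tau$.

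If $y_0\in\omstar$, the second statement is proved in the same way, with $v$ and $q$ in place of $u$ and $p$. If $y_0\in\partial\omstar$, then \eqref{flat} and \eqref{cover} show that $\Sigma$ is tangent to the $y_2$-axis at $0$. So $\Sigma$ is a graph over that axis near $0$, and the hypothesis of the second statement cannot occur.
\end{proof}

\section{Estimate of the Mass}
Given small $\tau,\epsilon>0$ and a small slope $m$, define $\hat x=(a,\xi)$ and $\hat y=(\eta,b)$ by
\begin{equation}\label{rescale}
x_1=\tau a,\quad x_2=mx_1+\epsilon\tau\xi,\qquad y_1=-my_2+\epsilon\tau\eta,\quad y_2=\tau b.
\end{equation}
Then $x\cdot y=\epsilon\tau^2(a\eta+\xi b)$, and both changes of variables have Jacobian $\epsilon\tau^2$. Put $\chat=c/(\epsilon\tau^2)$, and let $W\subset\Gamma_\tau$ consist of the points with $(\hat x,\hat y)\in[-1,1]^4$. We use sequences $(\tau_j,\epsilon_j,m_j)\to0$ and often omit the index.

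\begin{thm}\label{thm:mass}
Suppose $\nabla^2_{\hat x,\hat y}\chat_j$ converges uniformly on $[-1,1]^4$ to a matrix function that is everywhere invertible. Then $\gamma(W_j)=o(\epsilon_j\tau_j^2)$.
\end{thm}
\begin{proof}
We first show, by the argument of \cite{MPW}, that the rescaled set $\hat W$ has bounded $\HH^2$-measure. Given $\delta>0$, divide $[-1,1]^4$ into finitely many cubes, on each of which $\nabla^2_{\hat x,\hat y}\chat_j$ is within $\delta$ of a constant matrix $A$ for all large $j$. The norms of $A$ and $A^{-1}$ are bounded independently of $\delta$. If two points of $\hat W$ in the same cube differ by $(\Delta\hat x,\Delta\hat y)$, then \eqref{monotone} gives $\Delta\hat x\cdot A\Delta\hat y\geq-\delta\lvert\Delta\hat x\rvert\lvert\Delta\hat y\rvert$. For a small fixed $\delta$ it follows that
\begin{equation*}
\lvert\Delta\hat x\rvert^2+\lvert\Delta\hat y\rvert^2\leq C\lvert\Delta\hat x+A\Delta\hat y\rvert^2.
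\end{equation*}
So in each cube $\hat W$ is a Lipschitz image of a bounded planar set, and $\HH^2(\hat W)\leq C$.

Let $X$ be the set of points of $\pi(W)\setminus K$ at which $u$ is twice differentiable and \eqref{jacobian} holds. It has full measure in $\pi(W)$. Let $\hat X$, $\hat T$, and $\hat w=\nabla^2_{\hat x,\hat y}\chat\,\nabla\hat T$ be the rescaled objects. From \eqref{rescale}, $\hat w$ is symmetric and nonnegative, $\det\hat w=\det w$, and $\hat w_{22}=\epsilon w_{22}$. We apply the area formula twice. In the new variables it gives
\begin{equation*}
\int_{\hat X}\hat w_{11}\,d\hat x\leq C\int_{\hat X}\lvert\nabla\hat T\rvert\,d\hat x\leq C\HH^2(\hat W)\leq C.
\end{equation*}
In the old variables, since the graph of $T$ over $X$ avoids $Z$, it gives
\begin{equation*}
\int_{\hat X}\hat w_{22}\,d\hat x=\tau^{-2}\int_Xw_{22}\,dx\leq C\tau^{-2}\HH^2(\Gamma_\tau\setminus Z)\to0,
\end{equation*}
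by \eqref{density}. Now $\hat w_{11}\hat w_{22}\geq\det\hat w\geq1/C$, so the Cauchy--Schwarz inequality shows that $\lvert\hat X\rvert\to0$. By \eqref{marginals}, $\gamma(W)\leq C\epsilon\tau^2\lvert\hat X\rvert$.
\end{proof}

We now identify the limits of the rescaled costs. Write
\begin{equation*}
\hat R(a,b)=\frac{R(\tau a,m\tau a,-m\tau b,\tau b)}{\epsilon\tau^2}.
\end{equation*}
In the variables $(\hat x,\hat y)$, each first derivative $R_{x_i}$, $R_{y_i}$ has $C^2$ norm $O(\tau^3)$. Integrating $R_{x_2}$ and $R_{y_1}$ from the plane $\{\xi=\eta=0\}$, we get
\begin{equation}\label{costerror}
\left\lVert\frac{R}{\epsilon\tau^2}-\hat R(a,b)\right\rVert_{C^2([-1,1]^4)}\leq C\tau^2,
\end{equation}
however small $\epsilon$ is.

\begin{lemma}\label{lem:cost}
Fix $2<\sigma<s$ and an integer $N>\sigma$. Suppose $\epsilon_j\geq\tau_j^{\sigma-2}$ and $W_j=\Gamma_{\tau_j}$. Then the Taylor polynomials $Q_j$ of $\hat R_j$ of degree $N$ are bounded and divisible by $a^2b^2$, and
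\begin{equation*}
\chat_j-(a\eta+\xi b+Q_j(a,b))\to0\qquad\text{in }C^2([-1,1]^4).
\end{equation*}
\end{lemma}
\begin{proof}
The $C^2$ norm of $\hat R_j-Q_j$ is $O(\tau^{N+1-\sigma})$. That of $R_1/(\epsilon\tau^2)$ is $O(\tau^{s-\sigma})$, or zero. With \eqref{costerror}, this gives the convergence. Divisibility holds because $R$ and $\nabla R$ vanish on $\{x=0\}$ and $\{y=0\}$.

By \eqref{monotone}, any two points of $\hat W_j$ satisfy
\begin{equation*}
Q_j(a,b)+Q_j(a',b')-Q_j(a,b')-Q_j(a',b)\geq-C.
\end{equation*}
Suppose $\lVert Q_j\rVert\to\infty$ and $Q_j/\lVert Q_j\rVert\to\bar Q$ along a subsequence. By \eqref{cover}, $\bar Q$ satisfies the same inequality on the whole square, with $0$ on the right. Exchanging $b$ and $b'$ shows that equality holds. Taking $a'=b'=0$ then gives $\bar Q=0$, which is impossible.
\end{proof}

\section{Decay Estimate}
\begin{thm}\label{thm:decay}
For every $2<\sigma<s$ we have $h(\tau)=O(\tau^{\sigma-1})$ as $\tau\to0$.
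\end{thm}
\begin{proof}
We measure the distance from $\Gamma_\tau$ to the nearest null plane by
\begin{equation*}
E(\tau)=\frac1\tau\min_{m\in\R}\,\sup_{\Gamma_\tau}\max(\lvert x_2-mx_1\rvert,\lvert y_1+my_2\rvert),
\end{equation*}
and let $m(\tau)$ be a minimizer. For small $\tau$, the set $\Gamma_\tau$ contains a point with $\lvert x_1\rvert\geq\tau/2$. With \eqref{flat}, this shows that
\begin{equation}\label{slopes}
E(\tau)\to0,\qquad m(\tau)\to0,\qquad\lvert m(\tau)-m(\tau/4)\rvert\leq CE(\tau).
\end{equation}
We claim that
\begin{equation}\label{improve}
E(\tau/4)=o\left(E(\tau)+\tau^{\sigma-2}\right).
\end{equation}
Iterating \eqref{improve} gives $E(\tau)=O(\tau^{\sigma-2})$. Summing \eqref{slopes} then gives $m(\tau)=O(\tau^{\sigma-2})$, and the theorem follows.

To prove \eqref{improve}, take any $\tau_j\to0$. It is enough to verify the claim along a subsequence. Rescale with $\epsilon_j=E(\tau_j)+\tau_j^{\sigma-2}$ and $m_j=m(\tau_j)$, so that $W_j=\Gamma_{\tau_j}$. By Lemma~\ref{lem:cost} we may assume that $\chat_j\to a\eta+\xi b+Q(a,b)$ in $C^2$, where $Q$ is a polynomial divisible by $a^2b^2$. The mixed Hessian of this limit has determinant one, so Theorem~\ref{thm:mass} gives
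\begin{equation}\label{nomass}
\gamma(\Gamma_{\tau_j})=o(\epsilon_j\tau_j^2).
\end{equation}

\emph{The limit set.} To each point of $\Gamma_{\tau_j}$ attach the number
\begin{equation*}
\phi=\frac{u(x)}{\epsilon_j\tau_j^2}-\xi b.
\end{equation*}
It is bounded, by \eqref{support} applied to this point and the origin. We may therefore assume that the sets of points $(a,\xi,\eta,b,\phi)$ converge in the Hausdorff distance to a compact set $\hat\Gamma\subset\R^5$. This set contains the origin, and by \eqref{cover} it projects onto the square $\{\lvert a\rvert,\lvert b\rvert\leq1\}$. In the limit, \eqref{support} says that any two points of $\hat\Gamma$ satisfy
\begin{equation*}
\phi-\phi'\geq\eta'(a-a')-\xi(b-b')+Q(a,b')-Q(a',b').
\end{equation*}
Hence $\phi$ is a Lipschitz function of $(a,b)$. Taking $a=a'$ shows that $-\xi$ is a supergradient of $\phi$ in $b$. Taking $b=b'$ shows that $\eta$ is a subgradient of $\phi-Q$ in $a$. So over an interior point of the square at which $\phi$ is differentiable, $\hat\Gamma$ has exactly one point, and there
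\begin{equation}\label{generating}
\xi=-\phi_b,\qquad\eta=\phi_a-Q_a.
\end{equation}

\emph{The limit is a plane.} Choose Borel maps $(\xi_j,\eta_j):[-1,1]^2\to[-1,1]^2$ such that $(a,\xi_j,\eta_j,b)$ is a rescaled point of the compact set $Z'\cap\Gamma_{\tau_j}$ whenever there is one over $(a,b)$. By \eqref{cover}, there is one outside a set of measure $o(1)$. By \eqref{generating}, $(\xi_j,\eta_j)\to(-\phi_b,\phi_a-Q_a)$ in $L^1$.

Let $I=(-\frac12,\frac12)$, and take $a,b,b'\in I$ such that there are points of $Z'$ over $(a,b)$ and $(a,b')$. By Lemma~\ref{lem:fill} at scale $\tau_j/2$, the slice at $a$ of the rescaled set $\pi(\Gamma_{\tau_j})$ has length at least $\lvert\xi_j(a,b)-\xi_j(a,b')\rvert$. So \eqref{marginals} and \eqref{nomass} give
\begin{equation*}
\int_{I^3}\lvert\xi_j(a,b)-\xi_j(a,b')\rvert\,da\,db\,db'\leq C\,\frac{\gamma(\Gamma_{\tau_j})}{\epsilon_j\tau_j^2}+o(1)\to0.
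\end{equation*}
The second part of Lemma~\ref{lem:fill} gives the same conclusion for $\lvert\eta_j(a,b)-\eta_j(a',b)\rvert$. Therefore
\begin{equation*}
\phi_{bb}=0,\qquad\phi_{aa}=Q_{aa}
\end{equation*}
as distributions on $I^2$. It follows that $Q_{aabb}=0$, and so $Q=0$, since it is divisible by $a^2b^2$. Then $\phi$ equals $-\mu ab$ plus an affine function on $I^2$, for some constant $\mu$, and \eqref{generating} holds over every point of $I^2$. As the origin lies in $\hat\Gamma$, we find $\xi=\mu a$ and $\eta=-\mu b$ there.

Testing $E(\tau_j/4)$ with the slope $m_j+\epsilon_j\mu$ now gives $E(\tau_j/4)=o(\epsilon_j)$, which is \eqref{improve}.
\end{proof}

\begin{cor}\label{cor:split}
All Taylor coefficients of $R(x_1,0,0,y_2)$ at the origin of degree less than $s$ vanish.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:decay}, Lemma~\ref{lem:cost} applies with $m_j=0$ and $\epsilon_j=C\tau_j^{\sigma-2}$. A coefficient of degree $i$ appears in $Q_j$ multiplied by $\tau_j^{i-\sigma}/C$, so it vanishes if $i<\sigma$.
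\end{proof}

\section{Doubling Estimate}\label{sec:doubling}
The next estimate plays the role of Aleksandrov's strict convexity theorem for the planar Monge--Amp\`ere equation.

\begin{thm}\label{thm:doubling}
Suppose that $s=\infty$ and $R(x_1,0,0,y_2)\equiv0$ near the origin. Then $h(2\tau)\leq Ch(\tau)$ for all small $\tau$.
\end{thm}
\begin{proof}
Let $H>0$ be the supremum of $\max(\lvert x_2\rvert,\lvert y_1\rvert)$ over $\Gamma[\tau,\tau/8]$. We will show that for small $\tau$,
\begin{equation}\label{growth}
\max(\lvert x_2\rvert,\lvert y_1\rvert)\leq CH\qquad\text{on }\Gamma[\tau/2,4\tau].
\end{equation}
The facts we use, including \eqref{marginals}, Lemma~\ref{lem:fill}, and Theorem~\ref{thm:mass}, are unchanged when $(x_1,x_2)$ is exchanged with $(y_2,y_1)$. The exchanged form of \eqref{growth}, at scale $4\tau$, carries a bound on $\Gamma[\tau/2,4\tau]$ over to $\Gamma[16\tau,2\tau]\supset\Gamma_{2\tau}$. Since $H\leq h(\tau)$, this proves the theorem.

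By hypothesis, $\lvert R\rvert\leq C\tau^3(\lvert x_2\rvert+\lvert y_1\rvert)$ when all coordinates are at most $44\tau$ in size. So \eqref{monotone} gives, for two points of $\Gamma_{44\tau}$,
\begin{multline}\label{almostmonotone}
(x_1-x_1')(y_1-y_1')+(x_2-x_2')(y_2-y_2')\\
\geq-C\tau^3(\lvert x_2\rvert+\lvert x_2'\rvert+\lvert y_1\rvert+\lvert y_1'\rvert).
\end{multline}
Let $(x,y)\in\Gamma[\tau/2,44\tau]$. By \eqref{cover} there is $(x',y')\in\Gamma[\tau,\tau/8]$ with $\lvert x_1'\rvert\geq\frac9{10}\tau$ and $x_1'y_1\geq0$. For this choice, \eqref{almostmonotone} yields
\begin{equation*}
\left(\tfrac25-C\tau^2\right)\lvert y_1\rvert\leq\left(\lvert y_2\rvert/\tau+\tfrac18+C\tau^2\right)\lvert x_2\rvert+CH.
\end{equation*}
Thus
\begin{equation}\label{y1bound}
\lvert y_1\rvert\leq3\left(1+\lvert y_2\rvert/\tau\right)\lvert x_2\rvert+CH\qquad\text{on }\Gamma[\tau/2,44\tau],
\end{equation}
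and it remains to bound $x_2$.

Suppose that along a sequence $\tau\to0$ there are points $(x^*,y^*)\in\Gamma[\tau/2,4\tau]$ such that $\rho=\lvert x_2^*\rvert$ satisfies $H=o(\rho)$. Replacing $(x,y)$ by $(-x,-y)$ if necessary, assume $x_2^*=\rho$. By \eqref{cover}, for every $x_1\in[-\tau/2,\tau/2]$ outside a set of measure $o(\tau)$, there are points $(x^0,y^0)$ and $(x^+,y^+)$ of $Z'$ with this first coordinate and with
\begin{equation*}
\lvert y_2^0\rvert\leq\tau/8,\qquad21\tau\leq y_2^+\leq22\tau.
\end{equation*}
From \eqref{y1bound}, $\lvert y_1^*\rvert\leq15\rho+CH$ and $\lvert y_1^+\rvert\leq69\lvert x_2^+\rvert+CH$. We also have $\lvert x_1^+-x_1^*\rvert\leq\tau$ and $17\tau\leq y_2^+-y_2^*\leq26\tau$. Applying \eqref{almostmonotone} to $(x^+,y^+)$ and $(x^*,y^*)$, we get
\begin{equation*}
17\rho-26\lvert x_2^+\rvert\leq15\rho+69\lvert x_2^+\rvert+o(\rho+\lvert x_2^+\rvert).
\end{equation*}
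Hence $\lvert x_2^+\rvert\geq\rho/50$, while $\lvert x_2^0\rvert\leq H=o(\rho)$.

The segment $[x^0,x^+]$ therefore contains an interval of length $\rho/60$ on which $\lvert x_2\rvert\leq\rho$. By Lemma~\ref{lem:fill}, each point of this interval is the projection of a point of $\Gamma[\tau/2,44\tau]$. By \eqref{y1bound}, that point has $\lvert y_1\rvert\leq136\rho$. Integrating in $x_1$ and using \eqref{marginals}, we find
\begin{equation*}
\gamma\left(\Gamma_{44\tau}\cap\{\lvert x_2\rvert,\lvert y_1\rvert\leq136\rho\}\right)\geq\tau\rho/C.
\end{equation*}
This set is the set $W$ for the scale $44\tau$, the slope $m=0$, and $\epsilon=136\rho/(44\tau)$. Here $\epsilon\to0$ by \eqref{flat}. Since $\hat R=0$ and $R_1=0$, \eqref{costerror} shows that $\chat\to\hat x\cdot\hat y$ in $C^2$. Theorem~\ref{thm:mass} then gives $\gamma(W)=o(\tau\rho)$, a contradiction.
\end{proof}

\section{Conjugate Points}
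In this section we are in setting (R). Using an orthonormal frame on $B$, write $p\neq0$ in polar coordinates $(r,\theta)$. By the Gauss lemma, $\partial_\theta Y=J(x,r,\theta)\,n$, where $n$ is the unit normal to the geodesic at its endpoint. The function $J$ is smooth, and it is analytic in $\theta$ if the metric is analytic. A point of $\Gamma$ is conjugate exactly when $r>0$ and $J=0$. We define its \emph{order} to be the order of vanishing of $J$ in $\theta$.

\begin{thm}\label{thm:conjugate}
The conjugate points of finite order in $Z$ form an $\HH^2$-null set. Those of infinite order project to a subset of $B$ of dimension at most one, and there are none if the metric is analytic.
\end{thm}
\begin{proof}
Let $(x_0,p_0)\in Z$ be conjugate of order at least $k\geq1$. Let $p_\theta$ be $p_0$ rotated by the angle $\theta$, and let $y_\theta$, $q_\theta$ be attached to $(x_0,p_\theta)$. Deforming the geodesic $t\mapsto\exp_{x_0}(tp_\theta)$ near its two ends, and using the first variation of energy, we have in local coordinates
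\begin{multline*}
-\tfrac12d^2(x,y_0)\geq-\tfrac12\lvert p_0\rvert^2+p_\theta\cdot(x-x_0)+q_\theta\cdot(y_0-y_\theta)\\
-C_0\lvert x-x_0\rvert^2-C\lvert y_0-y_\theta\rvert^2
\end{multline*}
for $x$ near $x_0$ and $\theta$ small. The constant $C_0$ depends only on $M$ and the chart, because the geodesic has length at most $\operatorname{diam}M$. We may thus assume that $\kappa\geq2C_0$.

We have $\lvert\partial_\theta y_\theta\rvert\leq C\lvert\theta\rvert^k$ and $q_\theta\cdot\partial_\theta y_\theta=0$. Hence $\lvert y_\theta-y_0\rvert\leq C\lvert\theta\rvert^{k+1}$ and
\begin{equation*}
q_\theta\cdot(y_\theta-y_0)=\int_0^\theta(q_\theta-q_t)\cdot\partial_ty_t\,dt=O(\lvert\theta\rvert^{k+2}).
\end{equation*}
Now $u(x)\geq-\frac12d^2(x,y_0)-v(y_0)$, with equality at $x_0$. Writing $z_0=p_0+\kappa x_0$, we obtain
\begin{equation}\label{conjugatesupport}
\ubar(x)-\ubar(x_0)-z_0\cdot(x-x_0)\geq(p_\theta-p_0)\cdot(x-x_0)-C\lvert\theta\rvert^{k+2}.
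\end{equation}

Let $z=z_0+p_\theta-p_0$. The maximum defining $\ubar^*(z)$ is attained near $x_0$, so \eqref{conjugatesupport} gives
\begin{equation*}
\ubar^*(z)\leq\ubar^*(z_0)+x_0\cdot(z-z_0)+C\lvert\theta\rvert^3.
\end{equation*}
If $\Psi$ is differentiable at $z_0$, the nonnegative matrix $\nabla^2\ubar^*(z_0)$ therefore annihilates $\partial_\theta p_\theta\vert_{\theta=0}$. This means that the tangent plane to $G$ contains $\partial_\theta$.

At a point of order exactly $k$, the function $\partial_\theta^{k-1}J$ vanishes, and its derivative along $\partial_\theta$ does not. But the locally Lipschitz function $(\partial_\theta^{k-1}J)\circ\Psi$ has zero differential almost everywhere on its zero set. So the points of order $k$ form a null set.

Suppose now that the order is infinite. If the metric is analytic, then $y_\theta\equiv y_0$. Every $(x_0,p_\theta)$ then lies in $\Gamma$, which is impossible because $u$ is differentiable at $x_0$.

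In the smooth case, let $\omega(\rho)$ be the mean of the left side of \eqref{conjugatesupport} over the circle $\lvert x-x_0\rvert=\rho$. That side is nonnegative. So the choice $\theta=\rho^{1/k}$ gives $\omega(\rho)\geq\rho^{1+1/k}/C$ for small $\rho$. The function $\omega$ is convex and $\omega(0)=0$, so for almost every $\rho$,
\begin{equation*}
\omega(\rho)\leq\rho\,\omega'(\rho)\leq C\,\Delta\ubar(B_\rho(x_0)).
\end{equation*}
The finite measure $\Delta\ubar$ thus has positive upper $(1+1/k)$-density at $x_0$. By \cite[Theorem 2.56]{AFP}, such points form a set of $\sigma$-finite $\HH^{1+1/k}$-measure. Since $k$ is arbitrary, the dimension is at most one.
\end{proof}

\section{Structure of the Derivative}
\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Suppose that $Z$ has a null point. By Corollary~\ref{cor:split} and analyticity, $R(x_1,0,0,y_2)\equiv0$. Since $h>0$, Theorem~\ref{thm:doubling} gives $h(\tau)\geq\tau^N$ for some $N$ and all small $\tau$. This contradicts Theorem~\ref{thm:decay}.

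So there are no null points, and $\HH^2(Z)=0$ by Lemma~\ref{lem:aenull} and Theorem~\ref{thm:conjugate}. By \eqref{areacontrols}, $\lvert D^2u\rvert(K)=0$. As $B$ and $K$ were arbitrary, the singular part of $D^2u$ is concentrated on $\NN$. The $SBV$ statement follows from the end of Section~\ref{sec:prelim}. Finally, $\NN$ does not meet an open set on which $T$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
The set $\NN$ has dimension at most one. In view of \eqref{areacontrols}, Lemma~\ref{lem:aenull}, and Theorem~\ref{thm:conjugate}, it remains to bound the dimension of the projection of the null points.

Fix $2<\sigma<s$, and let $\zeta$ be a null point. By Theorem~\ref{thm:decay}, $\pi(\Gamma\cap B_\tau(\zeta))$ lies in the image, under a fixed smooth map, of a rectangle with sides $C\tau$ and $C\tau^{\sigma-1}$. So there is an integer $i$ such that, for all $\tau<1/i$, this set can be covered by at most $i\tau^{2-\sigma}$ discs of radius $\tau^{\sigma-1}$. Let $Z_i$ be the set of null points for which a given $i$ works.

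Since $\Psi$ is bi-Lipschitz, $Z_i$ can be covered by $C\tau^{-2}$ balls of radius $\tau$ centered in $Z_i$. Hence $\pi(Z_i)$ can be covered by $Ci\tau^{-\sigma}$ discs of radius $\tau^{\sigma-1}$, and its dimension is at most $\sigma/(\sigma-1)$. We take the union over $i$ and let $\sigma\uparrow s$.
\end{proof}

\begin{rmk}
In the coordinates \eqref{normalform}, the coefficient of $x_1^2y_2^2$ in $R$ is a nonzero multiple of the Ma--Trudinger--Wang tensor on the orthogonal pair $(e,e^*)$. Suppose that, in setting (E), $s>4$ and this tensor never vanishes on orthogonal pairs of nonzero vectors. Then Corollary~\ref{cor:split} already excludes null points. So Theorem~\ref{thm:analytic} also holds for such costs, whichever sign the tensor has.
\end{rmk}

\appendix
\section{Construction of the Examples}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $F\in C^s(\R)$ be convex, with $F'$ a homeomorphism of $\R$. Let $F^*$ be its Legendre transform and $\psi=(F')^{-1}$. Set
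\begin{equation*}
c(x,y)=x\cdot y-2F(y_2-x_1).
\end{equation*}
With $t=y_2-x_1$, we have $\nabla_xc=(y_1+2F'(t),y_2)$ and $\nabla_yc=(x_1,x_2-2F'(t))$. So (A1) holds, and $\det\nabla^2_{x,y}c=1$. For $u(x)=x_1x_2+F^*(x_2)$ and $v(y)=y_1y_2+F^*(-y_1)$,
\begin{equation*}
u+v-c=\left[F^*(x_2)+F(t)-x_2t\right]+\left[F^*(-y_1)+F(t)+y_1t\right]\geq0.
\end{equation*}
Equality holds exactly on the graph of
\begin{equation*}
T(x)=(-x_2,\ x_1+\psi(x_2)),
\end{equation*}
which is an area preserving homeomorphism of the plane. Thus $T$ is the optimal map between the uniform densities on $\Omega=(0,1)\times(F'(0),F'(1))$ and $\omstar=T(\Omega)$. The boundary of $\omstar$ consists of two segments and two monotone graphs, so it is rectifiable.

We now choose $F$. Start from $[0,1]$. At step $j\geq1$, remove from the middle of each remaining interval an open interval of length $\ell_j=2^{-j}j^{-2}$. The total length removed is $\sum\frac1{2j^2}<1$, so we are left with a Cantor set $L$ of positive measure. Fix $\chi\in C^\infty(\R)$ that is positive on $(0,1)$ and zero elsewhere. Put $F''=0$ on $L$. On each removed interval $(t_0,t_0+\ell)$, put
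\begin{equation*}
F''(t)=\ell^{s-2}\chi\left(\frac{t-t_0}\ell\right),
\end{equation*}
with $e^{-1/\ell}$ in place of $\ell^{s-2}$ if $s=\infty$. Outside $[0,1]$, put $F''=e^{-1/\operatorname{dist}(t,[0,1])}$. Then $F\in C^s$ and $F'$ is a homeomorphism.

The set $F'(L)$ has measure zero, and $\psi$ is smooth outside it. So the singular part of $D\psi$ is the image $\nu$ under $F'$ of Lebesgue measure on $L$, and $\lvert D^cT\rvert=dx_1\otimes\nu\neq0$. This measure vanishes on sets of dimension less than one, which settles the case $s=\infty$.

Let $s<\infty$ and $0<\beta<\frac1{s-1}$. If two points $t<t'$ of $L$ are first separated at step $j$, then
\begin{equation*}
t'-t\leq2^{1-j},\qquad F'(t')-F'(t)\geq\ell_j^{s-1}/C.
\end{equation*}
Hence $t'-t\leq C_\beta(F'(t')-F'(t))^\beta$. It follows that $\lvert D^cT\rvert$ gives mass at most $C_\beta\rho^{1+\beta}$ to each disc of radius $\rho$. It therefore vanishes on sets of dimension less than $1+\beta$.
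\end{proof}

\end{document}
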